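\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\ex}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Char}{\operatorname{Char}}

\begin{document}

\title[Square-root cancellation for Axiom A flows]{Spectral analysis of Axiom A flows:\\ square-root cancellation for almost every time change}
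\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
After almost every smooth time change, an Axiom A flow with strong transversality has only finitely many Pollicott--Ruelle resonances beyond any line to the right of an explicit threshold. The threshold is obtained by halving the entropy in the variational formula for the pressure, and it gives the error term in the long time expansion of correlations of differential forms. Likewise, the zeta function of a basic set of entropy $h>0$ has finitely many zeros and poles in $\re z\geq h/2+\eps$, and its closed orbits are counted with a square-root error.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented smooth manifold of dimension $n$, and let $V$ be a smooth vector field with flow $\varphi^t$. The action of the flow on differential forms in large times is recorded by the \emph{correlation function}
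\begin{equation}\label{e:corr}
\boxed{C_{\psi_1,\psi_2}(t):=\int_M\varphi^{-t*}(\psi_1)\wedge\psi_2,\qquad \psi_1\in\Omega^k(M),\ \psi_2\in\Omega^{n-k}(M).}
\end{equation}
Its Laplace transform
\begin{equation}\label{e:lap}
\boxed{\hat C_{\psi_1,\psi_2}(z):=\int_0^{\infty}e^{-tz}C_{\psi_1,\psi_2}(t)\,dt}
\end{equation}
converges for $\re z$ large. The usual program has two steps. One first continues $\hat C_{\psi_1,\psi_2}$ meromorphically; the poles are the \emph{Pollicott--Ruelle resonances}, or \emph{correlation spectrum}. One then tries to recover the asymptotics of \eqref{e:corr} from these poles.

For Axiom A flows \cite{Sm} the first step, begun by Pollicott \cite{Po} and Ruelle \cite{Ru87}, is now well understood. Continuation to $\IC$ was proved for Anosov flows in \cite{BL,FS,GLP,DZ}, and near one basic set by Dyatlov and Guillarmou \cite{DG1}. Dang and Rivi\`ere \cite{DR} obtained it globally on $M$ for linearizable Morse--Smale flows, by constructing anisotropic Sobolev spaces adapted to all the basic sets at once. Meddane \cite{Me} extended this to all Axiom A flows with strong transversality.

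The second step depends on the resonances with large imaginary part, about which a continuation theorem says nothing. Mixing can be arbitrarily slow \cite{Ru83,Po}. A spectral gap is known under regularity assumptions on the invariant foliations \cite{Do1,ABV}, for contact Anosov flows \cite{Li,Ts10}, and for mixing Anosov flows in dimension three \cite{TZ}. For general basic sets, superpolynomial mixing is typical \cite{Do2,FMT}. The gaps in these works are either not explicit or expressed through extremal expansion rates.

\textbf{From a discrete spectrum to a square-root gap.}
There is a precise prediction for the true size of the gap. At frequency $b$, about $e^{ht}$ orbits of length close to $t$ contribute to \eqref{e:lap}, each with a phase $e^{-ib\ell}$. If these phases behaved like independent random variables, the sum would have $e^{ht/2}$ effective terms. So for a typical system the entropy should be halved at high frequency. This prediction goes back to Dolgopyat and Pollicott \cite{DP}. It is discussed in \cite{Na}, stated as a conjecture for partially expanding maps by Faure and Weich \cite{FW}, and stated for convex co-compact surfaces by Jakobson and Naud \cite{JN}. For zeta functions it is a Riemann hypothesis with finitely many exceptions. The closest results known to us are Tsujii's error term for generic expanding semiflows \cite{Ts18}, Gossart's study of traces with a random roof function up to a small multiple of $\log b$ \cite{Go}, and Moy's gap for random covers of large degree \cite{Mo}.

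This article proves the predicted gap for almost every smooth time change of an Axiom A flow. The dimension is arbitrary, and no contact structure, pinching or regularity of the foliations is assumed.

\section{Statement of the main results}

We fix a Riemannian metric on $M$. All vector fields and forms are $C^\infty$. For a smooth function $\rho>0$, we write $V_\rho:=V/\rho$.

\subsection{Random time changes}
For $i\geq1$, let $Y_i\subset M$ be a maximal $2^{-i}$-separated set. For $y\in Y_i$, fix $\theta_{i,y}\in C^\infty(M,[0,1])$, equal to $1$ on $B(y,2^{1-i})$ and supported in $B(y,2^{2-i})$, with $\|\theta_{i,y}\|_{C^r}\leq C_r2^{ir}$. Let $\omega=(\omega_{i,y})$ be independent random variables with a common density $\varpi\in C_c^\infty((-1,1))$ such that $\varpi(0)>0$. Set
\begin{equation}\label{e:random}
r_\omega:=\sum_{i\geq1}e^{-i^2}\sum_{y\in Y_i}\omega_{i,y}\,\theta_{i,y}.
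\end{equation}
The series converges in $C^\infty(M)$, uniformly in $\omega$.

\begin{defi}
A property holds for \textbf{almost every time change} of $V$ if, for \emph{every} $\rho_0\in C^\infty(M)$, it holds for $V_\rho$ with $\rho=\rho_0+r_\omega$, for almost every $\omega$ such that $\rho>0$.
\end{defi}

This is genericity in the spirit of prevalence \cite{HSY}. Since $r_\omega$ is arbitrarily $C^\infty$-small with positive probability, such a property holds for a $C^\infty$-dense set of time changes.

\subsection{A gap in the correlation spectrum}
For an ergodic invariant probability measure $\mu$ of $V$, let $h(\mu)$ be its entropy, let $\lambda_1(\mu)\geq\dots\geq\lambda_n(\mu)$ be its Lyapunov exponents, and let $\lambda^+(\mu)$ be the sum of the positive ones. Define
\begin{equation}\label{e:sigma}
\boxed{\sigma_k(V):=\sup_\mu\Big\{\tfrac12h(\mu)+\lambda_1(\mu)+\dots+\lambda_{n-k}(\mu)-\lambda^+(\mu)\Big\},}
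\end{equation}
where Dirac masses at fixed points are excluded and $\sup\emptyset=-\infty$. In particular $\sigma_k(V)\leq h_{\rm top}/2$. Let $\mathcal R_k(V)$ be the set of poles of all the functions $\hat C_{\psi_1,\psi_2}$ with $\psi_1\in\Omega^k(M)$.

\begin{theo}[Square-root gap]\label{t:gap}
Let $V$ be an Axiom A vector field with strong transversality. For almost every time change $V_\rho$, for every $0\leq k\leq n$ and every $\sigma>\sigma_k(V_\rho)$, the set $\mathcal R_k(V_\rho)\cap\{\re z\geq\sigma\}$ is finite. If it has no point on the line $\re z=\sigma$, there are $C$ and $r$ such that the correlation functions of $V_\rho$ satisfy, for all $\psi_1,\psi_2$ and $t\geq0$,
$$\Big|C_{\psi_1,\psi_2}(t)-\sum_{z_0\in\mathcal R_k(V_\rho),\ \re z_0>\sigma}\operatorname{Res}_{z=z_0}\big(e^{tz}\hat C_{\psi_1,\psi_2}(z)\big)\Big|\leq Ce^{\sigma t}\|\psi_1\|_{C^r}\|\psi_2\|_{C^r}.$$
\end{theo}

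The definitions are recalled in Section~\ref{s:review}. Anosov flows and Morse--Smale flows satisfy the hypothesis, and the supports of $\psi_1,\psi_2$ are unrestricted. The case $k=n$ gives a global form of exponential mixing.

\begin{coro}\label{c:mix}
Suppose in addition that $V$ has no attracting closed orbit. For almost every time change there is $c>0$ such that, for every $\psi_1\in\Omega^n(M)$ and $\psi_2\in C^\infty(M)$,
$$C_{\psi_1,\psi_2}(t)=\sum_{\Lambda\ \mathrm{attractor}}\Big(\int_{W^s(\Lambda)}\psi_1\Big)\int\psi_2\,d\mu_\Lambda+O(e^{-ct}),$$
where $\mu_\Lambda$ is the SRB measure of $V_\rho$ on $\Lambda$.
\end{coro}

\subsection{Closed orbits}
Let $\Lambda$ be a basic set which is neither a fixed point nor a closed orbit, and let $h>0$ be the topological entropy of $V_\rho$ on $\Lambda$. Its zeta function is
$$\zeta(z):=\prod_{\gamma\subset\Lambda\ \mathrm{primitive}}\big(1-e^{-z\ell_\gamma}\big)^{-1},$$
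where $\ell_\gamma$ is the period of $\gamma$ for $V_\rho$. The product converges for $\re z>h$, has a simple pole at $h$ \cite{PP}, and extends meromorphically to $\IC$ \cite{DG2,BWS}. Let $m_z$ be the order of $z$ as a pole, counted negatively for a zero.

\begin{theo}[Riemann hypothesis up to finitely many exceptions]\label{t:zeta}
Let $V$ be any Axiom A vector field and let $\Lambda$ be as above. For almost every time change and every $\sigma>h/2$, the function $\zeta$ has finitely many zeros and poles in $\{\re z\geq\sigma\}$, and
$$\boxed{\#\{\gamma\subset\Lambda\ \text{primitive}:\ \ell_\gamma\leq t\}=\sum_{\re z>\sigma}m_z\int_1^t\frac{e^{zs}}{s}\,ds+O(e^{\sigma t}).}$$
\end{theo}

For geodesic flows of hyperbolic surfaces, such a formula follows from Selberg's trace formula with error exponent $3h/4$. For earlier power savings in variable curvature, see \cite{PS,GLP}.

\begin{rema}
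Some time changes must be excluded: for a suspension with constant roof, $\zeta$ is periodic. The theorems give no information on any individual flow, and in particular they do not settle the conjecture of \cite{JN}. We also do not prove the reverse inequality, that infinitely many resonances approach the threshold.
\end{rema}

\subsection{About the proofs}
At frequency $|z|\sim T$, the anisotropic spaces reduce the problem to polynomially many correlation integrals. To absorb the polynomial losses, these integrals must be estimated up to time $C_1\log T$, with $C_1$ \emph{arbitrarily large}. At such times a smooth perturbation is far from making the phases of distinct orbits independent.

The new observation is that very little independence is needed. Let $\eta=(\log T)^{-K}$. If two orbit segments are at Hausdorff distance more than $\eta$, a single coefficient of \eqref{e:random} decorrelates their phases. If they are within $\eta$, the second can be assembled from pieces of the first, and these pieces have length about $K\log\log T$. A segment of length $t\leq C_1\log T$ allows only $e^{O(t/K)}$ such assemblies. The second moment is therefore diagonal up to a factor $e^{\eps t}$ (Lemma~\ref{l:main}).

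The other ingredients are adapted from the literature. Moment estimates for random smooth perturbations are familiar from the Fourier decay of random images of measures \cite{Ek}. Our spaces are those of \cite{FRS,FS,DR,Me}, with an escape function built from the quadratic forms of Lewowicz \cite{Le}. The comparison of traces with operator norms follows the mollification argument of \cite{GLP}.

\subsection{Organization of the article}
Section~\ref{s:review} collects facts on Axiom A flows. Sections~\ref{s:escape} and~\ref{s:sobolev} construct the escape function and the spaces. Section~\ref{s:random} contains the probabilistic argument. Theorems~\ref{t:gap} and~\ref{t:zeta} are proved in Sections~\ref{s:gap} and~\ref{s:zeta}. The appendix treats fixed points.

\section{Review on Axiom A flows}\label{s:review}

\subsection{Definitions}
We refer to \cite{FH} for this paragraph. A flow is \emph{Axiom A} if its nonwandering set is the disjoint union of finitely many hyperbolic fixed points and of a hyperbolic set in which closed orbits are dense. The nonwandering set then splits into finitely many \emph{basic sets}. Each basic set $\Lambda$ has arbitrarily small \emph{isolating neighborhoods}, that is, compact neighborhoods $\cN$ with $\bigcap_t\varphi^t(\cN)=\Lambda$. Every $x\in M$ lies on the strong stable manifold $W^{ss}$ of a nonwandering point, and on the strong unstable manifold $W^{uu}$ of a nonwandering point. \emph{Strong transversality} means that
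\begin{equation}\label{e:transv}
T_xM=T_xW^{ss}+T_xW^{uu}+\IR V(x)\qquad\text{for every }x\in M.
\end{equation}
These notions are invariant under time changes.

From now on, $\varphi^t$ is always the flow of the fixed field $V$. For a function $F$ we write $F_t(x):=\int_0^tF(\varphi^sx)\,ds$. The flow of $V_\rho$ takes $x$ to $\varphi^tx$ in time $\rho_t(x)$. Its invariant measures are the $\rho\mu/\int\rho\,d\mu$, with $\mu$ invariant under $V$. For ergodic $\mu$, entropy and Lyapunov exponents are divided by $\int\rho\,d\mu$ (Abramov's formula).

\subsection{Volume and pressure}
Let $\Lambda$ be a basic set which is not a fixed point, and let $\cN$ be an isolating neighborhood. Set
$$\cN_t:=\{x:\varphi^sx\in\cN\text{ for }0\leq s\leq t\},\qquad B_t(x,\delta):=\{y:\max_{0\leq s\leq t}d(\varphi^sx,\varphi^sy)\leq\delta\}.$$
Fix $g\in C(M)$ with $g_t=\log|\det d\varphi^t|_{E^u}|$ on $\Lambda$. For $F\in C(M)$, let $P(F):=\sup_\mu\{h(\mu)+\int F\,d\mu\}$, the supremum being over invariant probability measures on $\Lambda$. A closed orbit $\gamma$ may be iterated. Its period for $V$ is $T_\gamma$, and $\gamma^\sharp$ is the underlying primitive orbit.

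\begin{lemm}\label{l:classical}
Let $\eps>0$ and $F\in C(M)$. For every small $\delta>0$ there is $C$ such that, for all $t\geq1$:
\begin{enumerate}
\item $\operatorname{vol}B_t(x,\delta)\leq Ce^{\eps t-g_t(x)}$ for $x\in\cN_t$;
\item $\sum_{x\in E}e^{F_t(x)}\leq Ce^{(P(F)+\eps)t}$ for every $(t,\delta)$-separated set $E\subset\cN_t$;
\item a ball $B_t(x,\delta)$ meets at most $C$ closed orbits $\gamma\subset\Lambda$ with $T_\gamma\in[t,t+1]$.
\end{enumerate}
\end{lemm}

\begin{proof}
These facts are classical. Apart from a bounded time at each end, an orbit segment in $\cN$ stays in any prescribed neighborhood of $\Lambda$. There, slice $B_t(x,\delta)$ by discs tangent to the unstable cone. Their images have bounded volume, and the Jacobian along them is at least $C^{-1}e^{g_t(x)-\eps t}$. This is the volume lemma (1) of \cite{BR,Yo}. Statement (2) is given by the proof of the variational principle \cite[Th.~9.10]{Wa}, because limits of empirical measures of segments in $\cN$ are carried by $\Lambda$. Statement (3) follows from expansivity: two such orbits coincide if their periods differ by less than $\delta$.
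\end{proof}

\subsection{Cocycles}
Let $\cE$ be a smooth vector bundle near $\cN$. Let $A_t(x):\cE_{\varphi^tx}\to\cE_x$ be smooth linear isomorphisms with $A_{t+s}(x)=A_t(x)A_s(\varphi^tx)$. Put $\lambda_A(\mu):=\lim_{t\to\infty}\frac1t\int\log\|A_t\|\,d\mu$ and
\begin{equation}\label{e:P}
\cP_{\Lambda,A}(\sigma,\rho):=\sup_\mu\Big\{\tfrac12h(\mu)+\lambda_A(\mu)-\int(g+\sigma\rho)\,d\mu\Big\}.
\end{equation}
The supremum can be restricted to ergodic measures on $\Lambda$, for which $\int g\,d\mu=\lambda^+(\mu)$. If $A$ is the pull-back on $(n-k)$-forms, Abramov's formula shows that
\begin{equation}\label{e:abramov}
\sigma>\sigma_k(V_\rho)\quad\Longrightarrow\quad\cP_{\Lambda,A}(\sigma,\rho)<0.
\end{equation}

\begin{lemm}\label{l:F}
Given $\sigma,\rho$ and $\eps>0$, there is $F\in C(M)$ such that $\|A_t\|\leq Ce^{F_t}$ on $\cN_t$ for all $t\geq0$, and $P(2F-2g-2\sigma\rho)\leq2\cP_{\Lambda,A}(\sigma,\rho)+\eps$.
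\end{lemm}

\begin{proof}
Let $F^{(l)}$ be a continuous extension to $M$ of $l^{-1}\log\|A_l\|$ on $\cN_l$. Cut $[0,t]$ into intervals of length $l$, use submultiplicativity, and average over the position of the cuts. This gives $\|A_t\|\leq C_le^{F^{(l)}_t}$ on $\cN_t$. As $l$ runs through the powers of $2$, $\int F^{(l)}d\mu$ decreases to $\lambda_A(\mu)$. Entropy is upper semicontinuous on the compact set of invariant measures of $\Lambda$. By Dini's argument, $P(2F^{(l)}-2g-2\sigma\rho)$ therefore decreases to $2\cP_{\Lambda,A}(\sigma,\rho)$.
\end{proof}

\section{Lifted dynamics and construction of an escape function}\label{s:escape}

Let $\Phi^t(x,\xi):=(\varphi^tx,(d\varphi^t(x)^T)^{-1}\xi)$ be the lift of the flow to $T^*M$. It preserves the closed cone $\Char:=\{\xi(V(x))=0\}$. A smooth fiberwise quadratic form $Q$ on $T^*M$ is \emph{adapted} to a compact set $\cN$ if $\frac{d}{dt}|_{t=0}\,Q\circ\Phi^t>0$ at every nonzero point of $\Char$ above $\cN$.

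\begin{lemm}\label{l:Q}
Every basic set has a neighborhood with an adapted form. Under strong transversality there is a form adapted to $M$.
\end{lemm}

\begin{proof}
The argument is that of \cite{Ma,Le}. Assume \eqref{e:transv}, and let $\xi\in\Char$ have a bounded orbit. Since $\xi(v)=\langle\Phi^t\xi,d\varphi^tv\rangle$, the covector $\xi$ vanishes on $TW^{ss}$, on $TW^{uu}$ and on $V$. Hence $\xi=0$. By compactness there is $t_1$ such that $\max_{|s|\leq t_1}|\Phi^s\xi|\geq2|\xi|$ on $\Char$.

Move to a time where this maximum is attained, and repeat. Each new maximum lies outside the preceding window, so all the moves go in the same direction. Thus $|\Phi^s\xi|\geq c2^{|s|/t_1}|\xi|$, either for all $s\geq0$ or for all $s\leq0$. For $t_0$ large we get $|\Phi^{t_0}\xi|^2+|\Phi^{-t_0}\xi|^2\geq3|\xi|^2$ on $\Char$. The form
$$Q(\xi):=\int_0^{t_0}\big(|\Phi^s\xi|^2-|\Phi^{-s}\xi|^2\big)\,ds$$
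has derivative $|\Phi^{t_0}\xi|^2+|\Phi^{-t_0}\xi|^2-2|\xi|^2\geq|\xi|^2$ there.

Above a basic set the same proof applies, by hyperbolicity alone. Positivity of the derivative persists on a neighborhood, by compactness.
\end{proof}

\begin{lemm}[Escape function]\label{l:escape}
Let $Q$ be adapted to $\cN=\bigcup_{0\leq s\leq4}\varphi^s(S)$, with $S$ compact. There are a conic neighborhood $\mathcal C$ of $\Char\setminus0$ above a neighborhood of $S$, a constant $c_0>0$, and smooth functions $\mathfrak m$ and $f>0$ on $T^*M\setminus0$, homogeneous of degrees $0$ and $1$, with the following property. For $N\geq1$, set $W:=f^{N\mathfrak m}$. Then, for $t\in[1,4]$ and $\xi\in\mathcal C$ with $|\xi|$ large,
$$\mathfrak m(\xi)\leq\mathfrak m(\Phi^t\xi),\qquad W(\xi)\leq e^{-c_0N}W(\Phi^t\xi).$$
\end{lemm}

\begin{proof}
Write $\xi'=\Phi^t\xi$ and $q=Q/|\xi|^2$. By compactness, $Q(\xi')\geq Q(\xi)+c|\xi|^2$ on a conic neighborhood $\mathcal C$ as in the statement. Hence, for some small $\delta>0$,
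$$q(\xi)\geq-\delta\quad\Longrightarrow\quad q(\xi')\geq\delta.$$
Let $\vartheta:\IR\to[-1,1]$ be smooth, odd and nondecreasing, with $\vartheta^{-1}(1)=[\delta,\infty)$. Set $\mathfrak m=\vartheta(q)$, and choose $f$ equal to $|Q|^{1/2}$ where $|q|\geq\delta/2$. Either $\mathfrak m(\xi)=-1$ or $\mathfrak m(\xi')=1$, which gives the first inequality. For the second, assume $f(\xi),f(\xi')\geq1$. There are three cases.

If $q(\xi)\geq\delta/2$, then $\mathfrak m(\xi')=1$ and $f(\xi')\geq e^{c_0}f(\xi)$. So $W(\xi)\leq f(\xi)^N\leq e^{-c_0N}W(\xi')$.

If $q(\xi')\leq-\delta/2$, then $\mathfrak m(\xi)=-1$ and $f(\xi)\geq e^{c_0}f(\xi')$. So $W(\xi)\leq e^{-c_0N}f(\xi')^{-N}\leq e^{-c_0N}W(\xi')$.

Otherwise $\mathfrak m(\xi')-\mathfrak m(\xi)\geq1-\vartheta(\delta/2)>0$, and $W(\xi)/W(\xi')\to0$ as $|\xi|\to\infty$.
\end{proof}

\section{Anisotropic Sobolev spaces}\label{s:sobolev}

\subsection{Definition and a Lasota--Yorke inequality}
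We use the calculus with symbols of variable order of \cite[App.~A]{FRS}. Products, commutators and changes of variables obey the usual rules, with remainders lower by almost one order and controlled by finitely many seminorms. After a modification at bounded frequencies, $W$ is the principal symbol of an operator $\bW$ which is invertible on $C^\infty(M)$, and $\bW^{-1}$ has principal symbol $1/W$. Define
$$\boxed{\cH:=\bW^{-1}L^2(M,\IC^D),\qquad\|u\|_\cH:=\|\bW u\|_{L^2}.}$$
For a smooth matrix-valued function $a$ with compact support in $(1,4)\times S$, let
$$K[a]u(x):=\int a(t,x)\,u(\varphi^tx)\,dt.$$

\begin{prop}\label{p:LY}
There is $C_0$, independent of $N$, and there are $C_N$ and $r=r(N)$ such that
$$\|K[a]u\|_\cH\leq C_0e^{-c_0N}\|a\|_{\infty}\|u\|_\cH+C_N\|a\|_{C^r}\|\bW u\|_{H^{-1/2}}.$$
\end{prop}

\begin{proof}
Let $\Theta_0$ be a pseudodifferential operator of order $0$ with symbol in $[0,1]$. Choose it microlocally equal to the identity near $\Char$, and with microsupport in $\mathcal C$ above a neighborhood of $S$. Let $\tilde\beta\in C^\infty(M,[0,1])$ equal $1$ near $S$ and be supported in that neighborhood.

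An integration by parts in $t$ gives $V^jK[a]=K[(V-\partial_t)^ja]$. The operator $V$ is elliptic on the microsupport of $1-\Theta_0$, and each $K[a]$ is bounded on the usual Sobolev spaces. Hence $(1-\Theta_0)K[a]$ maps any Sobolev space to any other, with norm at most $C\|a\|_{C^r}$ for some $r$.

For the remaining part, write
$$\bW\Theta_0\,a(t)\varphi^{t*}\bW^{-1}=a(t)P_t\,\varphi^{t*}+[\bW\Theta_0,a(t)]\,\tilde\beta\,\varphi^{t*}\bW^{-1},\qquad P_t:=\bW\Theta_0\tilde\beta\,\varphi^{t*}\bW^{-1}\varphi^{-t*}.$$
By Lemma~\ref{l:escape}, $P_t$ is a pseudodifferential operator of order $0$ whose principal symbol is at most $e^{-c_0N}$ in modulus at infinity. It is thus the sum of an operator of $L^2$-norm at most $2e^{-c_0N}$ and of a smoothing operator, uniformly in $t\in[1,4]$. For the same reason, the commutator term is $\varphi^{t*}$ followed by an operator of order $-1/2$, with seminorms at most $C\|a\|_{C^r}$. It remains to integrate in $t$.
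\end{proof}

\subsection{Averaged transfer operators}\label{ss:K}
Fix a probability density $\chi\in C_c^\infty((1,2))$ and a cutoff $\beta\in C^\infty(M,[0,1])$ supported in $S$. Given a cocycle $A$, embed $\cE$ in a trivial bundle $\IC^D$, and extend $A_t$ by zero on the orthogonal complement. Define
\begin{equation}\label{e:K}
\boxed{K_zu(x):=\beta(x)\int\chi(t)\,e^{-z\rho_t(x)}A_t(x)\,u(\varphi^tx)\,dt.}
\end{equation}
The space $\cH$ does not depend on $\rho$ or on $z$. Let $\rho>0$ range over a compact subset of $C^\infty(M)$, and fix $\sigma\in\IR$. For $\re z\geq\sigma$ and $|z|\leq4T$, the amplitude in \eqref{e:K} is bounded, and its $C^r$ norm is $O(T^r)$.

Let $\Delta\geq0$ be the Laplacian, and set
$$\Pi:=\bW^{-1}\mathbf 1_{[0,R^2]}(\Delta)\bW,\qquad R:=T^{2r+1}.$$
This is an orthogonal projector of $\cH$. By Proposition~\ref{p:LY}, given any $\kappa>0$ we can choose $N$ so that, for large $T$ and all such $z$,
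\begin{equation}\label{e:high}
\|K_z(1-\Pi)\|\leq\kappa,\qquad\|K_z\|\leq T^\ex,\qquad\operatorname{rank}\Pi\leq T^\ex.
\end{equation}

Here and below, $\ex$ is an exponent which may change from line to line. It may depend on $N$, but never on $T$, on the number $p$ of iterations, or on the constant $C_1$ in a restriction $p\leq C_1\log T$.

In a basis of eigenfunctions of $\Delta$, the matrix entries of $\Pi K_z^p\Pi$ are $L^2$ pairings
\begin{equation}\label{e:entries}
\langle K_z^pu,u'\rangle,\qquad\text{with}\quad\|u\|_{C^j}+\|u'\|_{C^j}\leq C_jT^{\ex(j+1)}\quad\text{for all }j.
\end{equation}
Indeed, $u$ and $u'$ are the images of eigenfunctions under $\bW^{-1}$ and $\bW^*$.

\begin{lemm}\label{l:iterate}
Let $\gamma_0>0$ and $\kappa\leq e^{-2\gamma_0}$. For every $\ex$ there are $C_1$ and $\ex'$ such that the following holds for large $T$. If $\|\Pi K_z^p\Pi\|\leq T^\ex e^{-\gamma_0p}$ for $0\leq p\leq C_1\log T$, then
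$$\|K_z^p\|\leq T^{\ex'}e^{-\gamma_0p/2}\qquad\text{for all }p\geq0.$$
\end{lemm}

\begin{proof}
Write $K=K_z$ and $K_{\rm hi}=K(1-\Pi)$. We have
$$\|K^{p+1}\Pi\|\leq\kappa\|K^p\Pi\|+\|K\|\,\|\Pi K^p\Pi\|.$$
Hence $\|K^p\Pi\|\leq T^{\ex''}e^{-\gamma_0p}$ for $p\leq C_1\log T$, with $\ex''$ independent of $C_1$. The identity
\begin{equation}\label{e:duhamel}
K^p=K_{\rm hi}^p+\sum_{j=0}^{p-1}K^{j+1}\,\Pi\,K_{\rm hi}^{p-1-j}
\end{equation}
then gives $\|K^p\|\leq T^{\ex'}e^{-\gamma_0p}$ in the same range, with $\ex'=\ex''+1$. Take $C_1>2\ex'/\gamma_0$ and $p_1=\lfloor C_1\log T\rfloor$. Then $\|K^{p_1}\|\leq e^{-\gamma_0p_1/2}$, and we conclude by submultiplicativity.
\end{proof}

\section{Square-root cancellation}\label{s:random}

\subsection{Freezing the first coefficients}\label{ss:freeze}
Let $\rho=\rho_0+r_\omega$. Let $\rho^J$ be the sum of $\rho_0$ and of the terms with $i\leq J$ in \eqref{e:random}. Then $\|\rho-\rho^J\|_\infty\leq\eps_J$, for a deterministic sequence $\eps_J\to0$. We \emph{freeze} the coefficients with $i\leq J$, and $\IE$ denotes the expectation over the others. The frozen data are \emph{$\sigma$-admissible} for $(\Lambda,A)$ if
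\begin{equation}\label{e:adm}
\min\rho^J>\eps_J\qquad\text{and}\qquad\cP_{\Lambda,A}(\sigma,\rho^J)+|\sigma|\eps_J<0.
\end{equation}

If $\rho>0$ and $\cP_{\Lambda,A}(\sigma,\rho)<0$, then \eqref{e:adm} holds for all large $J$. By Fubini's theorem, and since rational values of $\sigma$ suffice, it is enough to prove our theorems almost surely for fixed admissible frozen data. The function $\rho$ then stays in a compact set of positive smooth functions, as required in \S\ref{ss:K}.

\subsection{The second moment}

\begin{lemm}[Key lemma]\label{l:main}
Fix frozen data with $\min\rho^J>\eps_J$, a real number $\sigma$, and positive numbers $\eps,\delta,C_1,C_2$. The following holds for all large $T$. Let $1\leq m\leq C_1\log T$. Let $\nu$ be a finite positive measure on $M\times[m,m+1]$ such that
$$\nu\big(B_m(x,\delta)\times[m,m+1]\big)\leq\Theta\qquad\text{whenever }(x,t)\in\supp\nu.$$
Let $w$ be bounded and measurable, with $w$ and $\nu$ independent of $\omega$. Then, for $\re z\geq\sigma$ and $|z|\geq T/2$,
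\begin{multline*}
\IE\Big|\int w(x,t)\,e^{-z\rho_t(x)}d\nu\Big|^2\\
\leq(\log T)^2\,\Theta\,e^{\eps m+2|\sigma|\eps_J(m+1)}\int|w|^2e^{-2\sigma\rho^J_t(x)}d\nu+e^{-C_2m}\Big(\int|w|\,d\nu\Big)^2.
\end{multline*}
\end{lemm}

\begin{proof}
Choose $\Gamma\geq1$ such that $d(\varphi^sy,\varphi^sy')\leq e^{\Gamma s}d(y,y')$ for $s\geq0$. Put $K_*=4\Gamma/\eps$. Choose $i$ so that $\eta:=2^{3-i}$ satisfies
$$\tfrac12(\log T)^{-K_*}<\eta\leq(\log T)^{-K_*}.$$
For large $T$ we have $i>J$. Say that $(x,t)$ and $(x',t')$ are \emph{related} if the segments $\varphi^{[0,t]}x$ and $\varphi^{[0,t']}x'$ are within Hausdorff distance $\eta$. This relation is symmetric and does not depend on $\omega$. We expand the square as a double integral and treat the two kinds of pairs separately.

\emph{Unrelated pairs.} By symmetry, assume that a point $x_*$ of the first segment is at distance more than $\eta$ from the second. Choose $y\in Y_i$ with $d(x_*,y)\leq2^{-i}$. Then $\theta_{i,y}$ vanishes on the second segment and equals $1$ on $B(x_*,2^{-i})$. As $V$ is bounded and $t\geq1$,
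$$\tau:=\int_0^t\theta_{i,y}(\varphi^sx)\,ds\geq c2^{-i}.$$
The product $e^{-z\rho_t(x)-\bar z\rho_{t'}(x')}$ depends on $\omega_{i,y}$ only through the factor $\exp(-ze^{-i^2}\tau\,\omega_{i,y})$. Since $i=O(\log\log T)$, we have $|z|e^{-i^2}\tau\geq T^{1/2}$ for large $T$. Since $\rho>0$ and $\re z\geq\sigma$, the product is at most $e^{Cm}$ in modulus, for every $\omega$. We integrate by parts $j$ times in $\omega_{i,y}$ against the density $\varpi$, and get
$$\big|\IE\,e^{-z\rho_t(x)-\bar z\rho_{t'}(x')}\big|\leq C_jT^{-j/2}e^{Cm}.$$
As $T\geq e^{m/C_1}$, this is at most $e^{-C_2m}$ if $j$ is fixed large enough and $T$ is large. This gives the last term in the statement.

\emph{Counting related pairs.} Fix $(x,t)$. Define $L$ by $e^{\Gamma L}\eta=\delta/4$, so that $L\geq K_*(\log\log T)/(2\Gamma)$ for large $T$. Let $G\subset[0,t]$ be a grid of mesh $\delta/(4\|V\|_\infty)$. It has at most $Cm\leq(\log T)^2$ points.

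Let $(x',t')$ be related to $(x,t)$, and let $0\leq l\leq m/L$ be an integer. The point $\varphi^{lL}x'$ is within $\eta$ of some $\varphi^sx$ with $s\in[0,t]$. Let $s_l$ be a point of $G$ closest to $s$. A shift along the orbit is not expanded by the flow, so
$$d(\varphi^{lL+v}x',\varphi^{s_l+v}x)\leq\delta/4+\delta/4\qquad\text{for }0\leq v\leq L.$$
Two points $x'$ with the same sequence $(s_l)$ therefore stay $\delta$-close during $[0,m]$. The number of sequences is at most
$$(\log T)^{2(m/L+1)}\leq(\log T)^2e^{4\Gamma m/K_*}=(\log T)^2e^{\eps m}.$$
Thus the set of $(x',t')$ related to $(x,t)$ has $\nu$-measure at most $(\log T)^2e^{\eps m}\Theta$.

\emph{Contribution of related pairs.} Put $b(x,t):=|w(x,t)|\,e^{-\sigma\rho^J_t(x)+|\sigma|\eps_J(m+1)}$, which bounds $|we^{-z\rho_t}|$. We use $2bb'\leq b^2+b'^2$ and the symmetry of the relation. The related pairs then contribute at most $(\log T)^2e^{\eps m}\Theta\int b^2d\nu$.
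\end{proof}

\subsection{Decay near a basic set}
Let $T$ run through the powers of $2$, and set
$$Z_T:=\{z:\re z\geq\sigma,\ T\leq|z|\leq2T\}.$$

\begin{prop}\label{p:local}
Let $\Lambda$ be a basic set which is not a fixed point. Assume that $\cN=\bigcup_{0\leq s\leq4}\varphi^s(\supp\beta)$ is an isolating neighborhood of $\Lambda$, and that the frozen data are $\sigma$-admissible for $(\Lambda,A)$. There is $\gamma_0>0$ such that, for every large $N$, there is $\ex$ with the following property. Almost surely, for all large $T$,
$$\|K_z^p\|_{\cH\to\cH}\leq T^\ex e^{-\gamma_0p}\qquad\text{for all }z\in Z_T\text{ and }p\geq0.$$
\end{prop}

\begin{proof}
Choose $\sigma'<\sigma$ for which the data are still admissible, and put
$$\gamma_1:=-\cP_{\Lambda,A}(\sigma',\rho^J)-|\sigma'|\eps_J>0.$$
Fix a small $\eps$. Let $F$ be given by Lemma~\ref{l:F} for $(\sigma',\rho^J)$. Choose $\delta$ so small that Lemma~\ref{l:classical} applies and that $F$, $g$ and $\sigma'\rho^J$ oscillate by at most $\eps$ on balls of radius $\delta$.

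Let $u,u'$ be bounded by $1$, and let $1\leq p\leq C_1\log T$. By \eqref{e:K}, $\langle K_z^pu,u'\rangle$ is an average, for the probability measure $\prod\chi(t_j)dt_j$, of integrals
$$I=\int_{\cN_t}b(x)\,e^{-z\rho_t(x)}dx,\qquad t=t_1+\dots+t_p\in[p,2p].$$
Here $|b|\leq Ce^{F_t}$, and $b$ does not depend on $\omega$.

Apply Lemma~\ref{l:main} with $\sigma'$ in place of $\sigma$, $2C_1$ in place of $C_1$, and
$$m=\lfloor t\rfloor,\qquad\nu=e^{g_t}\mathbf 1_{\cN_t}dx\otimes\delta_t,\qquad w=be^{-g_t}.$$
By Lemma~\ref{l:classical}(1) we can take $\Theta=Ce^{2\eps t}$. Cover $\cN_t$ by the balls $B_t(x,\delta)$ centered on a maximal separated set. Parts (1) and (2) of that lemma give
$$\int|w|^2e^{-2\sigma'\rho^J_t}d\nu\leq C\int_{\cN_t}e^{2F_t-g_t-2\sigma'\rho_t^J}dx\leq Ce^{(P(2F-2g-2\sigma'\rho^J)+O(\eps))t}.$$
Also $\int|w|\,d\nu\leq e^{Ct}$. Taking $\eps$ small and $C_2$ large, we obtain $\IE|I|^2\leq C(\log T)^2e^{-\gamma_1t}$ for $\re z\geq\sigma'$ and $|z|\geq T/2$.

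By Jensen's inequality, \eqref{e:high} and \eqref{e:entries}, the Hilbert--Schmidt norm satisfies
$$\IE\|\Pi K_z^p\Pi\|_{\rm HS}^2\leq T^\ex e^{-\gamma_1p}.$$
The squared norm is subharmonic in $z$. Its supremum on $Z_T$ is therefore bounded by a constant times its integral over a fixed-width neighborhood of $Z_T$, which has area $O(T^2)$. Hence
$$\IE\sum_{0\leq p\leq C_1\log T}e^{\gamma_1p/2}\sup_{z\in Z_T}\|\Pi K_z^p\Pi\|^2\leq T^\ex,$$
with $\ex$ independent of $C_1$. The sum exceeds $T^{\ex+1}$ with probability at most $1/T$. By the Borel--Cantelli lemma, almost surely this happens for only finitely many $T$. We now choose $C_1$ as in Lemma~\ref{l:iterate}, and obtain the statement with $\gamma_0=\gamma_1/8$.
\end{proof}

The same conclusion holds near a fixed point, for every $\sigma$ and without randomness, when $A$ is the pull-back on forms. This is Proposition~\ref{p:fixed} in the appendix.

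\section{Proof of Theorem~\ref{t:gap}}\label{s:gap}

Let $A$ be the pull-back on $(n-k)$-forms. By \eqref{e:abramov} and \S\ref{ss:freeze}, we may fix frozen data which are $\sigma$-admissible for all basic sets other than fixed points. We use a form $Q$ adapted to $M$, so that one space $\cH$ serves for every cutoff $\beta$. This is the only use of strong transversality.

\subsection{Gluing the basic sets}
Let $K_z$ be the operator \eqref{e:K} with $\beta=1$. For each basic set $\Lambda_i$, choose $\beta_i$ equal to $1$ near $\Lambda_i$. Take their supports so small that the sets $\bigcup_{0\leq s\leq4}\varphi^s(\supp\beta_i)$ are disjoint isolating neighborhoods. Put $\beta_0=1-\sum\beta_i$ and $K_{(i)}=\beta_iK_z$, and expand $K_z^p=(\sum_iK_{(i)})^p$.

We have $K_{(i)}K_{(i')}=0$ for distinct nonzero $i,i'$. Moreover, $\supp\beta_0$ is covered by finitely many wandering open sets. So an orbit visits it at most $p_0$ times at instants separated by at least $1$, for some fixed $p_0$. Consequently $K_z^p$ is a sum of at most $C(p+1)^{p_0}$ products. Each has at most $p_0$ factors $K_{(0)}$, and at most $p_0+1$ other factors, which are powers of a single $K_{(i)}$.

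We apply \eqref{e:high} to $K_{(0)}$, and Propositions~\ref{p:local} and~\ref{p:fixed} to the powers. Almost surely, for large $T$ and some $\gamma_0>0$,
$$\|K_z^p\|\leq CT^\ex e^{-\gamma_0p}\qquad(z\in Z_T,\ p\geq0).$$
Thus $1-K_z$ is invertible for $\re z\geq\sigma$ and $|z|\geq T_0$, and its inverse has norm $O(|z|^\ex)$.

On $\{\re z>\sigma,\ |z|<4T\}$, \eqref{e:high} shows that $1-K_z$ is a holomorphic family of Fredholm operators of index $0$. By the analytic Fredholm theorem, $(1-K_z)^{-1}$ is meromorphic in $\{\re z>\sigma\}$. Since $\sigma$ can be lowered slightly, it has finitely many poles in $\{\re z\geq\sigma\}$.

\subsection{The resolvent of the time change}
For $\re z$ large, put
$$R(z):=\int_0^\infty e^{-z\rho_t}\varphi^{t*}dt,\qquad G_z:=\int_0^\infty\bar\chi(t)\,e^{-z\rho_t}\varphi^{t*}dt,$$
where $\bar\chi(t):=\mathbf 1_{t\geq0}\int_t^\infty\chi$. Taking Laplace transforms, one checks the renewal identity
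\begin{equation}\label{e:renewal}
\sum_{p\geq0}\chi^{*p}*\bar\chi=\mathbf 1_{[0,\infty)}.
\end{equation}
It gives $R(z)\psi=\sum_pK_z^pG_z\psi=(1-K_z)^{-1}G_z\psi$ for smooth $\psi$. The form $G_z\psi$ is smooth, with $\|G_z\psi\|_\cH\leq C\langle z\rangle^\ex\|\psi\|_{C^r}$ for some $r$. So $R(z)$ continues to $\{\re z\geq\sigma\}$ as a map from smooth forms to currents. It has finitely many poles and is polynomially bounded at infinity.

Let $\varphi_\rho^s$ be the flow of $V_\rho$, and let $R_\rho(z):=\int_0^\infty e^{-zs}\varphi_\rho^{s*}ds$. Then $\hat C_{\psi_1,\psi_2}(z)=\int\psi_1\wedge R_\rho(z)\psi_2$. Differentiating the relation $\varphi_\rho^{\rho_t(x)}x=\varphi^tx$ gives, at a point where $s=\rho_t(x)$,
$$\varphi_\rho^{s*}\psi=\varphi^{t*}\psi-\frac{d\rho_t}{\rho\circ\varphi^t}\wedge\varphi^{t*}\iota_V\psi,\qquad ds=(\rho\circ\varphi^t)\,dt.$$
We also have $e^{-z\rho_t}d\rho_t=-z^{-1}d(e^{-z\rho_t})$, and $R(z)$ commutes with $\iota_V$. Therefore
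\begin{equation}\label{e:timechange}
R_\rho(z)\psi=R(z)(\rho\psi)+z^{-1}\big(d\iota_VR(z)\psi-R(z)\,d\iota_V\psi\big).
\end{equation}
Only $R(z)$ in degree $n-k$ appears on the right. It follows that $\mathcal R_k(V_\rho)\cap\{\re z\geq\sigma\}$ is finite, and that
$$|\hat C_{\psi_1,\psi_2}(z)|\leq C|z|^\ex\|\psi_1\|_{C^r}\|\psi_2\|_{C^r}\qquad\text{for }\re z\geq\sigma,\ |z|\geq T_0.$$

\subsection{Conclusion}
Choose $z_1>|\sigma|$ and an integer $j\geq\ex+2$. Put $\mathcal D=\cL_{V_\rho}+z_1$, where $\cL$ is the Lie derivative. Then
$$R_\rho(z)\psi_2=\sum_{l<j}\frac{\mathcal D^l\psi_2}{(z+z_1)^{l+1}}+\frac{R_\rho(z)\mathcal D^j\psi_2}{(z+z_1)^j}.$$
The sum is the Laplace transform of a function which is $O(e^{\sigma t})$. The last term, paired with $\psi_1$, is $O(|z|^{-2})$ at infinity. We invert the Laplace transform and move the contour to $\re z=\sigma$. This gives the expansion in Theorem~\ref{t:gap}. \qed

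\section{Proof of Theorem~\ref{t:zeta}}\label{s:zeta}

Choose $\beta$ equal to $1$ near $\Lambda$, with support so small that $\cN$ is isolating and has an adapted form. Let $o$ be the orientation line bundle of $E^u$, extended as a flat bundle near $\Lambda$. For $0\leq j\leq n-1$, let $A^{(j)}$ be the pull-back cocycle on $\Lambda^j(\Char)\otimes o$. Then $\lambda_{A^{(j)}}\leq\lambda^+$. If $P_\gamma$ is the linearized Poincar\'e map of a closed orbit $\gamma\subset\Lambda$, we have
\begin{equation}\label{e:sign}
\sum_j(-1)^{j+\dim E^u}\frac{\tr A^{(j)}_\gamma}{|\det(1-P_\gamma)|}=1.
\end{equation}
Indeed, $\sum_j(-1)^j\tr\Lambda^jP_\gamma=\det(1-P_\gamma)$, and the sign of this number is $(-1)^{\dim E^u}$ times the holonomy of $o$.

By Abramov's formula, $\sigma>h/2$ implies $P(-2\sigma\rho)<0$. As in \S\ref{ss:freeze}, we may therefore fix frozen data such that $\min\rho^J>\eps_J$ and
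\begin{equation}\label{e:admzeta}
P(-2\sigma\rho^J)+2\sigma\eps_J<0.
\end{equation}
These data are $\sigma$-admissible for every $A^{(j)}$.

\subsection{Long orbits}
Put $k_p:=\bar\chi*\chi^{*(p+1)}$, which is supported in $[p+1,2p+4]$, and
$$S_p(z):=\sum_{\gamma\subset\Lambda}\ell_{\gamma^\sharp}\,k_p(T_\gamma)\,e^{-z\ell_\gamma}.$$
By \eqref{e:renewal}, $\sum_{p\geq0}k_p(t)=1$ for $t\geq2$. So, for $\re z$ large, $-\zeta'/\zeta$ equals $\sum_pS_p$ plus a finite sum over orbits with $T_\gamma<2$.

\begin{lemm}\label{l:trace}
There are $\ex$ and $\gamma_0>0$ such that almost surely, for large $T$, we have $|S_p(z)|\leq T^\ex e^{-\gamma_0p}$ for all $z\in Z_T$ and $p\geq0$.
\end{lemm}

\begin{proof}
By \eqref{e:sign}, it suffices to fix $A=A^{(j)}$ and to bound the sum $S_p^A$ in which each term of $S_p$ is multiplied by $\tr A_\gamma/|\det(1-P_\gamma)|$.

Let $K':=K[k_0\,\rho\,\beta\,e^{-z\rho_t}A_t]$, so that $\|K'\|\leq T^\ex$. The operator $K'K_z^p$ has the form $u\mapsto\int a(t,x)u(\varphi^tx)\,dt$. Its amplitude is supported where $x\in\cN_t$ and $p+1\leq t\leq2p+4$, and $\|a\|_{C^1}\leq Te^{\Gamma(p+1)}$. In this proof, $\Gamma$ denotes large constants \emph{independent of $N$}.

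Let $E_\delta$ be a standard mollifier, with kernel $e_\delta\geq0$ supported in $\{d(x,y)\leq\delta\}$ and with $E_\delta1=1$. The families $E_\delta$ and $\delta^{n+1}E_\delta$ are bounded among pseudodifferential operators of orders $0$ and $-n-1$ respectively. Hence on $\cH$ we have $\|E_\delta\|\leq C$ and $\|E_\delta\|_{\rm tr}\leq C\delta^{-n-1}$. We claim that, for $\delta\leq e^{-\Gamma(p+1)}$,
\begin{equation}\label{e:guillemin}
\big|\tr(K'K_z^pE_\delta)-S_p^A(z)\big|\leq\delta\,T\,e^{\Gamma(p+1)}.
\end{equation}

This is Guillemin's trace formula \cite{Gu} with a remainder. The trace equals
$$\iint\tr a(t,x)\,e_\delta(\varphi^tx,x)\,dx\,dt.$$
By the closing lemma, the integrand is supported within $C\delta$ of the pairs $(T_\gamma,x)$ with $x\in\gamma\subset\Lambda$. At most $e^{\Gamma(p+1)}$ closed orbits are involved. Near each of them, use flow box coordinates $x=(s,y)$, with $y$ transverse to the orbit. For fixed $s$, the map $(t,y)\mapsto\varphi^tx-x$ vanishes at $(T_\gamma,0)$, where its Jacobian is $|\det(1-P_\gamma)|$. The inverse of its derivative, and its second derivatives, are bounded by $e^{\Gamma(p+1)}$. We use this map as a change of variables, freeze the amplitude at $(T_\gamma,0)$, and integrate in $s$. Since $\beta=1$ on $\Lambda$ and $\int_{\gamma^\sharp}\rho=\ell_{\gamma^\sharp}$, this gives the term of $\gamma$ in $S_p^A$, with the error stated in \eqref{e:guillemin}.

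Take $\delta=T^{-1}e^{-(\Gamma+1)(p+1)}$. Then choose $N$ so large that Proposition~\ref{p:local} applies and that $\kappa\leq e^{-(n+1)(\Gamma+1)-1}$ in \eqref{e:high}. Insert \eqref{e:duhamel} in the trace. The first term contributes at most
$$\|K'\|\,\kappa^p\,\|E_\delta\|_{\rm tr}\leq T^\ex e^{-p}.$$
The others have rank at most $T^\ex$. By Proposition~\ref{p:local}, they contribute at most $T^\ex e^{-\gamma_0p}$ in total, where we may assume $\gamma_0<1$.
\end{proof}

It follows that $\zeta'/\zeta$ is holomorphic and $O(|z|^\ex)$ for $\re z\geq\sigma$ and $|z|\geq T_0$. Since $\zeta$ is meromorphic, it has finitely many zeros and poles in $\{\re z\geq\sigma\}$.

\subsection{Short orbits}
Choose $C_1$ such that $\sum_{p\geq C_1\log T}|S_p|\leq1$ on $Z_T$. On $Z_T$ we then have $\zeta'/\zeta=U_T'+O(1)$, where
$$U_T(z):=\sum_{\gamma\subset\Lambda}\frac{T_{\gamma^\sharp}}{T_\gamma}\,k(T_\gamma)\,e^{-z\ell_\gamma}.$$
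Here $0\leq k\leq1$ does not depend on $\omega$ and vanishes beyond $3C_1\log T$.

For an integer $m\geq1$, the terms with $T_\gamma\in[m,m+1)$ form an integral as in Lemma~\ref{l:main}. Namely, $w=k(t)/t$, and $\nu$ is the sum over these $\gamma$ of the time measure on $\gamma^\sharp$ times $\delta_{T_\gamma}$. By Lemma~\ref{l:classical}(3) we can take $\Theta=Cm$. By parts (2) and (3) of that lemma,
$$\int|w|^2e^{-2\sigma\rho^J_t}d\nu\leq Ce^{(P(-2\sigma\rho^J)+\eps)m}.$$
In view of \eqref{e:admzeta}, the $L^2$ norms in $\omega$ of these blocks are $O(e^{-cm}\log T)$. The orbits with $T_\gamma<1$ contribute $O(1)$. Hence $\IE|U_T(z)|^2\leq C(\log T)^2$.

This remains true with a slightly smaller $\sigma$. By Cauchy's formula, the same bound therefore holds for $U_T'$ on $Z_T$. We integrate on the line $\re z=\sigma$ and apply Markov's inequality and the Borel--Cantelli lemma. Almost surely, for large dyadic $T$, the integral of $|U_T'|^2$ over the part of this line in $Z_T$ is at most $T(\log T)^4$. By the Cauchy--Schwarz inequality,
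\begin{equation}\label{e:lindelof}
\int_{Z_T\cap\{\re z=\sigma\}}\Big|\frac{\zeta'}{\zeta}(z)\Big|\,|dz|\leq CT(\log T)^2.
\end{equation}

\subsection{Counting}
It is enough to treat rational $\sigma>h/2$ for which the line $\re z=\sigma$ has no zero or pole, since these values accumulate at $h/2$. Let
$$\Psi(t):=\sum_{\gamma\subset\Lambda,\ \ell_\gamma\leq t}\ell_{\gamma^\sharp}.$$
Let $\phi$ be a smooth probability density on $[-1,1]$, with $\hat\phi(z)=\int\phi(s)e^{-zs}ds$. For $v>0$,
$$\Psi_v(t):=\int\Psi(t-vs)\phi(s)\,ds=-\frac1{2\pi i}\int_{\re z=2h}\frac{\zeta'}{\zeta}(z)\,e^{zt}\,\hat\phi(vz)\,\frac{dz}{z}.$$
Take $v=e^{-ht}$ and move the contour to $\re z=\sigma$. This is allowed by the polynomial bound on $\zeta'/\zeta$. By \eqref{e:lindelof}, the new integral is at most
$$Ce^{\sigma t}\Big(1+\sum_{T\ \mathrm{dyadic}}\frac{(\log T)^2}{1+vT}\Big)=O(t^3e^{\sigma t}).$$
Since $\Psi$ is nondecreasing, $\Psi_v(t-v)\leq\Psi(t)\leq\Psi_v(t+v)$. Replacing $\hat\phi(vz)$ by $1$ and $t\pm v$ by $t$ changes the residues by $O(1)$. Thus
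$$\Psi(t)=\sum_{\re z>\sigma}m_z\frac{e^{zt}}{z}+O(t^3e^{\sigma t}).$$
Iterated orbits contribute $O(te^{ht/2})$ to $\Psi(t)$. Partial summation, with a slightly smaller $\sigma$, completes the proof. \qed

\begin{proof}[Proof of Corollary~\ref{c:mix}]
On every basic set which is not a fixed point, we have $\dim E^u\geq1$, because no closed orbit is attracting. Ruelle's inequality $h(\mu)\leq\lambda^+(\mu)$ gives $\sigma_n(V_\rho)\leq-\frac12\inf\lambda^+<0$. By Theorem~\ref{t:gap}, $C_{\psi_1,\psi_2}$ is an exponential polynomial plus $O(e^{-ct})$.

By Theorem~\ref{t:zeta}, the zeta function of an attractor other than a sink is not periodic. Such an attractor is therefore not a suspension with constant roof, so it is mixing. By \cite[\S5]{BR}, the basins of the attractors have full measure, and $C_{\psi_1,\psi_2}(t)$ converges to the stated limit. An exponential polynomial which converges as $t\to\infty$ does so exponentially fast.
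\end{proof}

\appendix

\section{Hyperbolic fixed points}

We recall the solution of Shilnikov's boundary value problem \cite{De}. Near a hyperbolic zero of $V_\rho$, take coordinates $(x^s,x^u)$ in which the local stable and unstable manifolds are flat. There are $\delta,\lambda>0$ with the following properties.

For $\tau\geq0$ and $|a|,|b|\leq\delta$, there is a unique orbit segment $(x(s))_{0\leq s\leq\tau}$ in the box of radius $2\delta$ with $x^s(0)=a$ and $x^u(\tau)=b$. It is smooth in $(s,\tau,a,b)$. Every derivative of $x^s(s)$ is $O(e^{-\lambda s})$, and every derivative of $x^u(s)$ is $O(e^{-\lambda(\tau-s)})$.

The constants $\delta$ and $\lambda$ do not depend on the order of the derivative, because all derivatives solve linear integral equations with the same contracting homogeneous part. They are uniform for $\rho$ in a compact set.

\begin{prop}\label{p:fixed}
Let $\beta$ equal $1$ near a hyperbolic fixed point, and assume that $\cN=\bigcup_{0\leq s\leq4}\varphi^s(\supp\beta)$ lies inside the box of radius $\delta$. Let $A$ be the pull-back on forms, and let $\sigma\in\IR$. For every large $N$ there is $\ex$ such that, for large $T$,
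$$\|K_z^p\|\leq T^\ex e^{-p/2}\qquad\text{for all }z\in Z_T\text{ and }p\geq0.$$
\end{prop}

\begin{proof}
By Lemma~\ref{l:iterate}, it suffices to bound the entries \eqref{e:entries} by $T^\ex e^{-p}$ for $p\leq C_1\log T$. Let $c_1$ be a large constant independent of $C_1$. For $p\leq c_1\log T$, the trivial bound $T^\ex e^{Cp}$ is enough, after increasing $\ex$. So assume $c_1\log T\leq p\leq C_1\log T$.

Fix an integer $q$ such that $\beta=1$ at every point whose orbit stays in the $2\delta$-box during $[-q,q]$. Absorb the last $q$ factors of $K_z^p$ into $u$, and the first $q$ into $u'$. This gives forms $\psi$ and $\psi'$ of complementary degrees, supported in $\cN$, with $C^j$ norms at most $C_jT^{\ex(j+1)}$. Consider a segment in the $2\delta$-box from $\supp\psi'$ to $\supp\psi$. It extends inside $\cN$ for a time $q$ at both ends, so all the remaining cutoffs equal $1$ on it. Hence
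$$\langle K_z^pu,u'\rangle=\int e^{-z\tau}\,\chi^{*(p-2q)}(t)\;dt\wedge\psi'(x(0))\wedge\psi(x(\tau)).$$
The integral is over the manifold of orbit segments, parametrized by $(\tau,a,b)$. The function $t=\int_0^\tau\rho(x(s))^{-1}ds$ is the duration of the segment for $V$. The integrand has compact support, on which $\tau$ is comparable to $p$.

The derivatives of $\chi^{*(p-2q)}$ are bounded uniformly in $p$, and those of $t$ are $O(\tau)$. The endpoints are $x(0)=(a,x^u(0))$ and $x(\tau)=(x^s(\tau),b)$. So every $\tau$-derivative which falls on $\psi$ or $\psi'$ comes with a factor $O(e^{-\lambda\tau})$. If $c_1$ is large, this factor compensates the loss $T^\ex$. The $j$-th derivative in $\tau$ of the amplitude is therefore at most $C_jT^\ex p^{j+1}$, with $\ex$ independent of $j$.

Integrating by parts $j$ times in $\tau$ gives
$$|\langle K_z^pu,u'\rangle|\leq C_jT^{\ex-j}p^{j+2}e^{Cp}.$$
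Since $p\leq C_1\log T$, this is at most $T^\ex e^{-p}$ when $j$ is large in terms of $C_1$.
\end{proof}

\end{document}
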